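# The optimal exponent in the higher-dimensional fractal uncertainty principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\beta_d(\nu)$ be the best exponent in Cohen's fractal uncertainty principle for $\nu$-porous sets in $\mathbb R^d$. For every $d\ge2$ and all small $\nu$ we prove
$$\exp\big(-\nu^{-C/\nu}\big)\le\beta_d(\nu)\le\exp\big(-\nu^{-c/\nu}\big),$$
where $c,C>0$ depend only on $d$. The best previous lower bound, due to Jin, Zhang and Zhang, was triply exponentially small. Our lower bound also holds for $d=1$, and its proof uses no Beurling–Malliavin theorem.

## 1. Introduction

A set $X\subset\mathbb R^d$ is *$\nu$-porous on balls from scales $\alpha_0$ to $\alpha_1$* if every ball of diameter $r\in(\alpha_0,\alpha_1)$ contains a point $x$ with $B(x,\nu r)\cap X=\emptyset$. It is *$\nu$-porous on lines* if the same holds for every line segment of length $r$. We write $\hat f(\xi)=\int e^{-2\pi ix\cdot\xi}f(x)\,dx$.

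The fractal uncertainty principle is the estimate
$$\operatorname{supp}\hat f\subset Y\quad\Longrightarrow\quad\|1_Xf\|_2\le C'h^\beta\|f\|_2. \tag{1}$$
Here $X\subset[-1,1]^d$ is $\sigma$-porous on balls from scales $h$ to $1$, and $Y\subset[-h^{-1},h^{-1}]^d$ is $\nu$-porous on lines from scales $1$ to $h^{-1}$. Let $\beta_d(\sigma,\nu)$ be the supremum of all $\beta$ for which (1) holds with $C'$ independent of $h,X,Y,f$. Put $\beta_d(\nu)=\beta_d(\nu,\nu)$.

### Previous results

Bourgain and Dyatlov [BD] proved that $\beta_1(\nu)>0$. Jin and R. Zhang [JZ] made their exponent explicit for regular sets. Cohen [Co], using work of Han and Schlag [HS], proved that $\beta_d(\nu)>0$ for all $d$. The best explicit bound I know is Theorem 1.1 of L. Jin, A. Zhang and H. Zhang [JZZ]:
$$\beta_d(\nu)\ge\exp\Big[-\exp\Big(\big(C\nu^{-2}|\log\nu|\big)^{C\nu^{-1}|\log\nu|}\Big)\Big]. \tag{2}$$
In other words, $\log\log\log(1/\beta_d(\nu))\le C\nu^{-1}\log^2(1/\nu)$.

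In the other direction, Kangabire [Ka] constructed Cantor sets whose exponent is exponentially small in a power of the base, and hence in a power of $1/\nu$. Better exponents are known under different hypotheses, for example for self-similar discrete Cantor sets [DJ] and for limit sets of dimension near $1/2$ [CD].

### New results

**Theorem 1.** For every $d\ge1$ there is $C=C(d)$ with the following property. Let $0<\sigma,\nu\le1/3$ and $0<h<1$. Let $X\subset\mathbb R^d$ be measurable and $\sigma$-porous on balls from scales $h$ to $1$. Let $Y\subset\mathbb R^d$ be $\nu$-porous on lines from scales $1$ to $h^{-1}$. Then every $f\in L^2(\mathbb R^d)$ with $\operatorname{supp}\hat f\subset Y$ satisfies
$$\|1_Xf\|_2\le2h^\beta\|f\|_2,\qquad\beta=\exp\big(-(\sigma\nu)^{-C/\nu}\big).$$

**Theorem 2.** For every $d\ge1$ there are $c,\nu_0>0$ such that, whenever $0<\sigma^d\le\nu\le\nu_0$,
$$\beta_d(\sigma,\nu)\le\exp\big(-(2\nu/\sigma^d)^{c/\nu}\big).$$

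If $\sigma^d\le\nu^2$, then $\nu/\sigma^d\ge\max(\nu^{-1},\sigma^{-1/2})\ge(\sigma\nu)^{-1/3}$. In this range the two theorems match.

**Corollary 3.** If $\nu$ is small and $\sigma^d\le\nu^2$, then $\log\log(1/\beta_d(\sigma,\nu))\asymp_d\nu^{-1}\log(1/(\sigma\nu))$. In particular, for every $d\ge2$,
$$\log\log\frac1{\beta_d(\nu)}\asymp_d\frac1\nu\log\frac1\nu\qquad(\nu\to0).$$

Thus Theorem 1 removes one exponential and one logarithm from (2), and for $d\ge2$ it is optimal up to the value of $C$. For $d=1$ and $\sigma=\nu$ a logarithmic gap remains: we obtain $c\nu^{-1}\le\log\log(1/\beta_1(\nu))\le C\nu^{-1}\log(1/\nu)$.

The spectral gap for quasi-Fuchsian manifolds in [JZZ, Theorem 1.2] is deduced there using (1) as a black box. Its size therefore improves to $\exp(-\nu^{-C/\nu})$, with the same porosity parameter $\nu$ of the limit set.

### Method and credits

Section 2 constructs a plurisubharmonic (psh) function that differs from $|\operatorname{Im}z|$ by a bounded amount and has a large Levi form near $Y$. This resembles Catlin's property (P) [Ca]. The construction combines Demailly's idea of concentrating Monge–Ampère mass [De] with the width functions of Alberti, Csörnyei and Preiss [ACP].

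Section 3 turns this weight into a unique continuation estimate. The use of Hörmander's $\bar\partial$ theorem in this subject is due to Bourgain and Cohen (see [Co]). Section 4 is the iteration over scales from [BD].

Section 5 proves Theorem 2. It uses a dimension count of Golod–Shafarevich type [GS], in the spirit of the quantum local lemma [AKS], followed by a product construction like those in [DJ, Ka].

### Notation and quoted results

Constants $c,C>0$ depend only on $d$. We write $\langle t\rangle=(1+|t|^2)^{1/2}$ and $z=x+iy\in\mathbb C^d$. Open balls in $\mathbb R^d$ and $\mathbb C^d$ are denoted by $B$ and $\mathbb B$. The open $r$-neighbourhood of $Y$ in $\mathbb R^d$ is $Y(r)$.

The Levi matrix of $u$ is $\mathcal Lu=(\partial_j\bar\partial_ku)$. For a subspace $V\subset\mathbb R^d$, $\Pi_V$ is the orthogonal projection onto $V$, extended complex linearly.

We use four standard results from complex analysis.

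* **(MA)** [CKNS] If $F$ is smooth and positive on a closed ball in $\mathbb C^d$, there is a psh function $U$, smooth on the closed ball, with $\det\mathcal LU=F$ and $U=0$ on the boundary.
* **(CLN)** [CLN] Let $\mathcal E\subset\mathbb C^n$ be the image of the unit ball under an invertible complex linear map. If $u_1,\dots,u_n$ are smooth and psh on $\mathcal E$, then $\int_{\mathcal E/2}dd^cu_1\wedge\dots\wedge dd^cu_n\le C_n\prod_i\sup_{\mathcal E}|u_i|$.
* **(OT)** [OT] If $\Phi$ is smooth and psh on $\mathbb B(\eta,1)$, there is a holomorphic $F$ on this ball with $F(\eta)=e^{\Phi(\eta)}$ and $\int|F|^2e^{-2\Phi}\le C$.
* **(H)** [Hö, Theorem 4.4.2] If $\Phi$ is psh on $\mathbb C^d$, $\eta\in\mathbb C^d$, and $g$ is a $\bar\partial$-closed $(0,1)$-form, then $\bar\partial w=g$ has a solution with $\int|w|^2e^{-2\Phi}\langle z-\eta\rangle^{-4}\le\int|g|^2e^{-2\Phi}$, provided the right side is finite.

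## 2. A weight with large Levi form on a line-porous set

Throughout this section $0<\nu\le1/3$. We prove the following by induction on $j$. Only the case $j=d$ is used later.

**Proposition 4.** For $0\le j\le d$ there is $C_j=C_j(d)\ge1$ with the following property. Let $A\ge1/\nu$ and $T=A^{C_j/\nu}$, and let $Y$ be $\nu$-porous on lines from scales $1$ to $T$. Then there is a smooth psh function $\varphi$ on $\mathbb C^d$ such that:

1. $\big|\varphi(z)-|y|\big|\le T$ and $|\nabla\varphi(z)|\le T$ for all $z$;
2. for each $\xi\in Y$ there is a $j$-dimensional subspace $V\subset\mathbb R^d$ with $\mathcal L\varphi\ge A\,\Pi_V$ on $\mathbb B(\xi,3)$.

The Monge–Ampère equation lets us make the determinant of a Levi matrix large near $Y$. Porosity on lines bounds the minor belonging to the directions already gained. Together these produce one new large direction.

### 2.1. A test function

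Write $x=(x_1,x')$ and $z=(z_1,z')$.

**Lemma 5.** Let $R\ge10$ and $\delta=R^{-\nu/4}$. Let $Y$ be $\nu$-porous on lines from scales $1$ to $9R$. There is a $(C/\nu)$-Lipschitz function $\theta:\mathbb R^d\to[0,C\delta R]$ with $\partial_1\theta\ge0$ almost everywhere, and with $\partial_1\theta\ge1$ almost everywhere on $O=Y(4)\cap\{|x_1|<4R\}$.

*Proof.* Put $\lambda=\nu/4$ and $r_0=8/\nu$. For a $\lambda$-Lipschitz map $\gamma:\mathbb R\to\mathbb R^{d-1}$, let $F_\gamma=\{s:(s,\gamma(s))\in O\}$. We first bound $|F_\gamma|$.

Let $I$ be an interval of length $r\in(r_0,8R]$ with midpoint $s_0$. The segment $I\times\{\gamma(s_0)\}$ contains a point $p$ at distance at least $\nu r$ from $Y$. If $s\in I$ and $|s-p_1|\le\lambda r$, then $|(s,\gamma(s))-p|\le\nu r/2$, so $s\notin F_\gamma$. Thus $I$ contains an interval of length $\lambda r$ missing $F_\gamma$. The two remaining intervals satisfy
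$$|I_1|^{1-\lambda}+|I_2|^{1-\lambda}\le2^\lambda\big((1-\lambda)r\big)^{1-\lambda}\le r^{1-\lambda},$$
because $\log2\le1-\lambda$. Start from $[-4R,4R]$ and repeat until all remaining intervals $I_k$ have length at most $r_0$. Then
$$|F_\gamma|\le r_0^\lambda\sum_k|I_k|^{1-\lambda}\le r_0^\lambda(8R)^{1-\lambda}\le C\delta R.$$

Following [ACP], define
$$\theta_0(x)=\sup_{\gamma(x_1)=x'}|F_\gamma\cap(-\infty,x_1)|,\qquad\theta(x)=\sup_{t\ge0}\big(\theta_0(x+te_1)-t\big).$$
Then $0\le\theta\le C\delta R$. Prolonging a curve by a segment shows that $\theta_0(x+v)\ge\theta_0(x)$ whenever $|v'|\le\lambda v_1$, and $\theta$ inherits this property. Also $\theta(x+te_1)\le\theta(x)+t$ for $t\ge0$. Hence $\theta$ is nondecreasing and $1$-Lipschitz in $x_1$. It is $\lambda^{-1}$-Lipschitz in $x'$, since
$$\theta(x+(0,v'))\le\theta(x+\lambda^{-1}|v'|e_1)\le\theta(x)+\lambda^{-1}|v'|.$$

Finally suppose $s>0$ and $[x,x+se_1]\subset O$. Then $\theta(x+se_1)\ge\theta_0(x+te_1)-t+s$ for every $t\ge0$. For $t\ge s$ this follows from the definition of $\theta$, and for $t<s$ it follows by prolonging curves horizontally. Therefore $\theta(x+se_1)\ge\theta(x)+s$. ∎

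**Lemma 6.** Under the hypotheses of Lemma 5, there is a smooth psh function $\psi$ on $\mathcal D=\{|z_1|<R,\ |y'|<R\}$ such that
$$|\psi(z)|\le C(\log R)^2\big(\delta R+\nu^{-2}\delta^{-1}|y'|\big),$$
and $\mathcal L\psi\ge e_1e_1^{\mathsf T}$ on $\mathcal D\cap\mathbb B(\xi,1)$ for every $\xi\in Y$.

*Proof.* Let $\theta_t$ be the mollification of $\theta$ at scale $t$ by a fixed nonnegative mollifier supported in the unit ball. Then $|\nabla_{x,t}^l\theta_t|\le C\nu^{-1}t^{1-l}$ for $l=1,2$. Fix $\chi\in C_c^\infty(-3,3)$ equal to $1$ on $[-2,2]$, and set
$$\Theta(s,z')=\chi(s/R)\,\theta_{\langle y'\rangle}(s,x').$$
Let $\nabla_1$ and $\nabla'$ be the real gradients in $z_1$ and $z'$. For $|y'|<R$,
$$|\Theta|\le C\delta R,\qquad|\nabla'\Theta|\le\frac C\nu,\qquad|\nabla'^2\Theta|+|\partial_s\nabla'\Theta|\le\frac C{\nu\langle y'\rangle}.$$

On $\mathbb C$, let $k$ be the convolution of $\log|\zeta|$ with a fixed smooth nonnegative function that is supported in $|\zeta|\le3$ and is at least $1$ on $|\zeta|\le2$. Then $|\nabla^lk|\le C\langle\zeta\rangle^{-l}$ for $l=1,2$. Define
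$$\psi_0(z)=\int_{\mathbb R}k(z_1-s)\,\partial_s\Theta(s,z')\,ds=\int_{\mathbb R}(\partial_{x_1}k)(z_1-s)\,\Theta(s,z')\,ds.$$

We have $\partial_1\bar\partial_1\psi_0=\frac14\int\Delta k(z_1-s)\,\partial_s\Theta\,ds$. On $\mathcal D$ only values $|s|\le2R$ contribute, so this is nonnegative. If moreover $z\in\mathbb B(\xi,1)$ with $\xi\in Y$, then $\Delta k(z_1-s)\ge2\pi$ and $\partial_s\Theta\ge1$ for $|s-x_1|\le1$. So $\partial_1\bar\partial_1\psi_0\ge1$ at such points.

The two formulas for $\psi_0$ give, on $\mathcal D$,
$$|\psi_0|\le C\delta R\log R,\qquad|\nabla'^2\psi_0|\le\frac{C\log R}{\nu\langle y'\rangle},\qquad|\nabla_1\nabla'\psi_0|\le\frac C\nu\min\Big(\frac{\log R}{\langle y'\rangle},\frac1{\langle y_1\rangle}\Big).$$
Bound the minimum by the geometric mean and apply the AM–GM inequality to the mixed terms. For $w=(w_1,w')\in\mathbb C^d$ this yields
$$\sum_{l,m}(\mathcal L\psi_0)_{lm}w_l\bar w_m\ge\Big(\partial_1\bar\partial_1\psi_0-\frac\delta{\langle y_1\rangle}\Big)|w_1|^2-\frac{Q}{\langle y'\rangle}|w'|^2,\qquad Q=\frac{C\log R}{\nu^2\delta}.$$

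Let $G''(t)=\langle t\rangle^{-1}$ with $G(0)=G'(0)=0$. Then $0\le G(t)\le C|t|\log R$ for $|t|\le R$. The function
$$\psi=\psi_0+4\delta\,G(y_1)+4Q\sum_{l\ge2}G(y_l)$$
has the required properties. ∎

### 2.2. Concentrating the determinant

**Lemma 7.** Let $\emptyset\ne Z\subset\mathbb B(0,1)$ and $0<r\le1/10$. Put $Z_r=Z+\mathbb B(0,r)$. There is a smooth psh function $v$ on $\mathbb B(0,1)$ with $|v|\le C\log(1/r)$, and with $\det\mathcal Lv\ge1/|Z_{2r}|$ on $Z$.

*Proof.* Choose a smooth $F>0$ on $\overline{\mathbb B}(0,4)$ with $\int F\le2$ and with $F\ge1/|Z_{2r}|$ on $Z_r$. Let $U\le0$ be given by (MA).

We bound $U$ by Błocki's argument [Bł]. Put $\rho=|z|^2-16$ and
$$I_l=\int_{\mathbb B(0,4)}(-U)^l(dd^c\rho)^l\wedge(dd^cU)^{d-l}.$$
For $l\ge1$, both $\rho$ and $(-U)^l$ vanish on the boundary, and $dd^c(-U)^l\ge-l(-U)^{l-1}dd^cU$. Moving one $dd^c$ from $\rho$ to $(-U)^l$ therefore gives $I_l\le16\,l\,I_{l-1}$. Hence $\int|U|^d\le C\int F\le C$.

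For $|z|<1$ and $0<t\le2$, let $m(t)$ be the mean of $U$ over the sphere of radius $t$ about $z$. This function is nonpositive, nondecreasing, and convex in $\log t$. The integral bound gives $m(1)\ge-C$. Convexity then gives $m(t)\ge-C(1+\log(1/t))$ for $t\le1$.

Let $v$ be the convolution of $U$ with a smooth radial probability density supported in $r/2<|z|<r$. Then $|v|\le C\log(1/r)$. The determinant bound follows from the concavity of $\det^{1/d}$ on positive Hermitian matrices. ∎

### 2.3. Gaining one direction

Let $A\ge\max(1/\nu,A_0)$, where $A_0=A_0(d)$ is large. Put
$$R=A^{44d/\nu},\qquad\delta=R^{-\nu/4}=A^{-11d},\qquad\Lambda=A^{22d+2}.$$
Then
$$\log R\le A^2,\qquad100\Lambda\le R,\qquad\nu^{-2}\delta^{-1}\Lambda^{-1}\le\delta. \tag{3}$$
For a subspace $V\subset\mathbb R^d$, define $|z|_V^2=|z-\Pi_Vz|^2+\Lambda^2|\Pi_Vz|^2$.

**Lemma 8.** Let $Y$ be $\nu$-porous on lines from scales $1$ to $9R$. Let $\dim V=j<d$, let $b\in\mathbb R^d$, and put $\Omega=\{|z-b|_V<R\}$. There is a smooth psh function $u$ on $\Omega$, with $|u|\le R$, that has the following property. For each $\xi\in Y$ with $|\xi-b|_V\le R/10$, there is a $(j+1)$-dimensional subspace $V'\subset\mathbb R^d$ such that
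$$\operatorname{Re}\int_{\mathbb B(\xi,3)}\mathcal Lu\ \ge\ A^2\,\Pi_{V'}.$$
Here the real part is taken entrywise.

*Proof.* After a real isometry, $b=0$ and $V$ is spanned by the last $j$ coordinate vectors. Write $z=(z_1,z'',z_V)\in\mathbb C\times\mathbb C^{d-j-1}\times\mathbb C^j$. Let $Y_0=\{\xi\in Y:|\xi|_V\le R/10\}$.

Consider any $2$-separated set $\mathcal N\subset Y_0$ with $N\ge1$ points. Let $Z$ be the disjoint union of the balls $\mathbb B(\xi,1)$, $\xi\in\mathcal N$. Then $Z\subset\{|z|_V<R/5,\ |y|<1\}$.

*Step 1: a large determinant.* Map $\Omega$ linearly onto the unit ball and apply Lemma 7 with $r=1/R$. Levi determinants and volumes transform by reciprocal factors. The set $Z+\{|z|_V<2\}$ has volume at most $CN$. We therefore obtain a smooth psh function $v$ on $\Omega$ such that, with $H=\mathcal Lv$,
$$|v|\le C\log R,\qquad\det H\ge c/N\quad\text{on }Z. \tag{4}$$

*Step 2: a small minor.* Let $H_V$ be the $j\times j$ block of $H$ belonging to $z_V$, with $\det H_V=1$ if $j=0$. We claim that
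$$\int_Z\det H_V\le C\delta R^{d-j}(\log R)^{d+1}. \tag{5}$$

Fix $z''$ with $|z''|<R/5$ and $|y''|<1$. In the corresponding slice consider the ellipsoid
$$\mathcal E=\{(z_1,z_V):|z_1|^2+\Lambda^2|z_V|^2<R^2/4\}.$$
It lies in $\Omega$, and the slice of $Z$ lies in $\mathcal E/2$. On $\mathcal E$ we have $|y'|\le1+R/(2\Lambda)\le R/\Lambda$. By (3), the function $\psi$ of Lemma 6 satisfies $|\psi|\le C\delta R(\log R)^2$ there.

On the slice of $Z$ we have $\mathcal L\psi\ge e_1e_1^{\mathsf T}$. So the positive form $(dd^cv)^j\wedge dd^c\psi$ has density at least $c\det H_V$ there. By (CLN), the integral of $\det H_V$ over the slice of $Z$ is at most $C\delta R(\log R)^{j+2}$. The admissible $z''$ form a set of volume at most $CR^{d-j-1}$. This proves (5).

*Step 3: a new direction at half of the points.* On $Z$ the matrix $H$ is positive definite. Let $\Sigma$ be the Schur complement of $H_V$ in $H$. It is a positive matrix of size $d-j$, and
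$$\det H=\det H_V\cdot\det\Sigma,\qquad H\ge\Sigma\oplus0.$$

Apply Markov's inequality twice to (5). For at least $N/2$ points $\xi\in\mathcal N$, we have $\det H_V\le CN^{-1}\delta R^{d-j}(\log R)^{d+1}$ on at least half of $\mathbb B(\xi,1)$. On that half, (3) and (4) give
$$\det\Sigma\ge cR^{-(d-j)}A^{11d-2(d+1)}\ge cR^{-(d-j)}A^{7d},$$
and hence $\operatorname{tr}\Sigma\ge cA^7/R$.

Thus $\operatorname{Re}\int_{\mathbb B(\xi,1)}\Sigma$ is a real positive matrix with trace at least $cA^7/R$. Its top unit eigenvector $e\in V^\perp$ satisfies
$$\operatorname{Re}\int_{\mathbb B(\xi,1)}\mathcal Lv\ge cA^7R^{-1}ee^{\mathsf T}. \tag{6}$$

*Step 4: all points.* Start with a maximal $2$-separated subset of $Y_0$, which has at most $CR^d$ points. Apply Steps 1–3, discard the points at which (6) holds, and repeat. The process ends after at most $C\log R$ rounds.

The sum $v^*$ of the resulting functions is psh and satisfies $|v^*|\le C(\log R)^2\le CA^4$. It satisfies (6) at every point of the original separated set, with $e$ depending on the point. Put
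$$u=c_1RA^{-4}v^*+\tfrac14\Lambda\langle\Pi_Vy\rangle.$$
For small $c_1=c_1(d)$ we have $|u|\le R$ on $\Omega$.

For $\xi\in Y_0$, the ball $\mathbb B(\xi,3)\subset\Omega$ contains the unit ball about a point of the separated set. Hence
$$\operatorname{Re}\int_{\mathbb B(\xi,3)}\mathcal Lu\ge cA^3ee^{\mathsf T}+c\Lambda\Pi_V\ge A^2\,\Pi_{V\oplus\mathbb Re}.\qquad∎$$

### 2.4. Proof of Proposition 4

For $j=0$ take $\varphi=\langle y\rangle$. Assume the proposition for some $j<d$. Since $A\ge3$, we may replace $A$ by a fixed power and assume $A\ge A_0$. Take $R,\Lambda$ as in §2.3 and put $T'=\Lambda^{2C_j/\nu}$. We choose $C_{j+1}$ so large that $T=A^{C_{j+1}/\nu}$ exceeds a large constant times $RT'$.

Apply the inductive hypothesis to $R^{-1}Y$, with $\Lambda^2$ in place of $A$, and call the resulting function $\varphi_0$. Put
$$\varphi_1(z)=R\varphi_0(z/R)+\sqrt{R^2+|y|^2}.$$
Then $\varphi_1$ is psh and $\big|\varphi_1-2|y|\big|\le2RT'$. For each $a\in Y$ there is a $j$-dimensional subspace $V_a$ with
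$$\mathcal L\varphi_1\ge cR^{-1}\mathcal L\big(|z|_{V_a}^2\big)\quad\text{on }\mathbb B(a,3R). \tag{7}$$

Let $a$ run over a maximal $R$-separated subset of $Y$. For each $a$, let $b$ run over a maximal subset of $Y\cap B(a,R)$ that is $(R/10)$-separated in the norm $|\cdot|_{V_a}$. The ellipsoids
$$\Omega_{ab}=\{|z-b|_{V_a}<R\}\subset\mathbb B(a,2R)$$
form a locally finite family with overlap at most $C$. Every $\xi\in Y$ satisfies $|\xi-b|_{V_a}\le R/10$ for some pair $(a,b)$.

Let $u_{ab}$ be given by Lemma 8 on $\Omega_{ab}$, and put
$$q_{ab}=16R^{-1}|z-b|_{V_a}^2-5R,\qquad w_{ab}=\max(u_{ab},q_{ab})-q_{ab}.$$
The maximum equals $u_{ab}$ on $\Omega'_{ab}=\{|z-b|_{V_a}<R/2\}$. It equals $q_{ab}$ where $|z-b|_{V_a}\ge3R/4$. Extend $w_{ab}$ by zero to $\mathbb C^d$. Then $0\le w_{ab}\le6R$ and, as distributions,
$$\mathcal Lw_{ab}\ge1_{\Omega'_{ab}}\mathcal Lu_{ab}-1_{\Omega_{ab}}\mathcal Lq_{ab}.$$

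Set $\varphi_2=\varphi_1+c_2\sum_{a,b}w_{ab}$, with $c_2=c_2(d)$ small. By (7) and bounded overlap,
$$\mathcal L\varphi_2\ge c_2\sum_{a,b}1_{\Omega'_{ab}}\mathcal Lu_{ab}\ge0,\qquad\big|\varphi_2-2|y|\big|\le CRT'.$$

Fix a smooth compactly supported probability density $\chi$ on $\mathbb C^d$ that is positive on $\overline{\mathbb B}(0,6)$. Define
$$\varphi(z)=\tfrac14\big[(\varphi_2*\chi)(z)+(\varphi_2*\chi)(\bar z)\big].$$
This function is smooth and psh. Both $\big|\varphi-|y|\big|$ and $|\nabla\varphi|$ are at most $CRT'\le T$.

Let $\xi\in Y$, and choose $(a,b)$ with $|\xi-b|_{V_a}\le R/10$. Then $\mathbb B(\xi,3)\subset\Omega'_{ab}$. Put $S=\int_{\mathbb B(\xi,3)}\mathcal Lu_{ab}$. On $\mathbb B(\xi,3)$ we have $\mathcal L(\varphi_2*\chi)\ge cS$.

This ball is invariant under conjugation, and the Levi matrix of $z\mapsto g(\bar z)$ is $\overline{(\mathcal Lg)(\bar z)}$. Therefore, on $\mathbb B(\xi,3)$,
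$$\mathcal L\varphi\ge c\operatorname{Re}S\ge cA^2\Pi_{V'}\ge A\,\Pi_{V'},$$
where $\dim V'=j+1$. ∎

## 3. Unique continuation at one scale

**Proposition 9.** Let $0<\sigma,\nu\le1/3$ and $K=(\sigma\nu)^{-C/\nu}$, where $C=C(d)$ is sufficiently large. Let $Y$ be $\nu$-porous on lines from scales $1$ to $K$. Let $U\subset\mathbb R^d$ be open, and suppose that every ball of diameter $1$ contains a point $x$ with $B(x,\sigma/2)\subset U$. Then, for $f\in L^2$,
$$\operatorname{supp}\hat f\subset\overline{Y(1)}\quad\Longrightarrow\quad\|f\|_2\le e^K\|1_Uf\|_2.$$

*Proof.* Let $A=(\sigma\nu)^{-p}$, with $p=p(d)\ge2$ large. Take $T$ and $\varphi$ from Proposition 4 with $j=d$, and put $\Phi=\sigma\varphi/2$ and $a=\sigma A/2$. We have $T\ge1/\sigma$, $A\ge9^p$, and $a/\log T\ge cA^{1/2}/\log A$. The constants $C$ in Steps 1–3 do not depend on $p$. So we may choose $p$ such that $T$ is large and
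$$T^Ce^{-a/4}\le\tfrac12 \tag{8}$$
for each of them.

*Step 1: entire functions.* Fix $\eta\in\overline{Y(1)}$. On $\mathbb B(\eta,1)$ we have $\mathcal L\Phi\ge aI$, so $\Phi_0=\Phi-2a|y|^2$ is psh there. Let $F$ be given by (OT) for $\Phi_0$. For $v\in\mathbb R^d$ with $|v|\le1$, put
$$G_v(z)=F(z)\exp\Big(-a\sum_l(z_l-\eta_l)^2+2\pi iv\cdot z\Big).$$
Then
$$|G_v|e^{-\Phi}=|F|e^{-\Phi_0}\,e^{-a|z-\eta|^2-2\pi v\cdot y}.$$

Let $\chi\in C_c^\infty(\mathbb B(\eta,1))$ be a translate of a fixed cutoff, equal to $1$ on $\mathbb B(\eta,1/2)$. By (H), the equation $\bar\partial w_v=G_v\bar\partial\chi$ has a solution with
$$\int|w_v|^2e^{-2\Phi}\langle z-\eta\rangle^{-4}\le Ce^{-a/2}.$$
The function $\Psi_v=\chi G_v-w_v$ is entire. So is $\Psi_v-e^{2\pi iv\cdot z}\Psi_0=e^{2\pi iv\cdot z}w_0-w_v$.

The weight $\Phi$ varies by $O(1)$ on balls of radius $1/T$. The mean value inequality on such balls gives
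$$|\Psi_v(z)|\le CT^d\langle z-\eta\rangle^2e^{\Phi(z)}\qquad(z\in\mathbb C^d),$$
$$|\Psi_v(\xi)-e^{2\pi iv\cdot\xi}\Psi_0(\xi)|\le CT^de^{-a/4}\langle\xi-\eta\rangle^2e^{\Phi(\xi)}\qquad(\xi\in\mathbb R^d).$$

Since $w_0$ is holomorphic on $\mathbb B(\eta,1/2)$, the same argument and (8) give $|w_0(\eta)|\le\frac12e^{\Phi(\eta)}$. Hence $|\Psi_0(\eta)|\ge\frac12e^{\Phi(\eta)}$. By Cauchy's estimate, $|\nabla\Psi_0|\le CT^{d+1}e^{\Phi(\eta)}$ on $\mathbb B(\eta,1/T)$. Consequently $|\Psi_0|\ge ce^\Phi$ on $B(\eta,r)$, where $r=T^{-d-2}$.

*Step 2: multipliers.* Put $\varepsilon=\sigma/(2(d+2)\sqrt d)$ and
$$m_v(z)=\Psi_v(z)\prod_{l=1}^d\Big(\frac{\sin\varepsilon(z_l-\eta_l)}{\varepsilon(z_l-\eta_l)}\Big)^{d+2}.$$
The product is bounded by $C\sigma^{-d-2}\langle z-\eta\rangle^{-d-2}e^{\sigma|y|/2}$. Write $\omega_\eta(\xi)=\langle\xi-\eta\rangle^{-d}e^{\Phi(\xi)}$. On $\mathbb R^d$ we obtain
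$$|m_v|\le T^C\omega_\eta,\qquad|m_v-e^{2\pi iv\cdot\xi}m_0|\le T^Ce^{-a/4}\omega_\eta,\qquad|m_0|\ge ce^\Phi1_{B(\eta,r)}. \tag{9}$$

Also $|m_v(z)|\le T^Ce^Te^{\sigma|y|}$ on $\mathbb C^d$. By the Paley–Wiener–Schwartz theorem, the Fourier multiplier $m_v(D)$ has convolution kernel supported in $|x|\le\sigma/(2\pi)$. Therefore
$$m_v(D)f=m_v(D)(1_Uf)\quad\text{on }U'=\{x:B(x,\sigma/4)\subset U\}. \tag{10}$$

*Step 3: a weighted estimate.* By hypothesis, $|U'\cap B(x,1)|\ge c\sigma^d$ for every $x$. For $g=m_0(D)f$, Fubini's theorem gives
$$\int_{|v|\le1}\|g(\cdot+v)\|_{L^2(U')}^2\,dv\ge c\sigma^d\|g\|_2^2.$$
So there is a $v$ with $\|g\|_2\le C\sigma^{-d/2}\|g(\cdot+v)\|_{L^2(U')}$. The Fourier transform of $g(\cdot+v)$ is $e^{2\pi iv\cdot\xi}m_0\hat f$. By (10) and Plancherel's theorem,
$$\|m_0\hat f\|_2\le C\sigma^{-d/2}\Big(\|m_v\widehat{1_Uf}\|_2+\|(m_v-e^{2\pi iv\cdot\xi}m_0)\hat f\|_2\Big).$$
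Inserting (9) gives
$$\|e^\Phi\hat f\|_{L^2(B(\eta,r))}\le T^C\|\omega_\eta\widehat{1_Uf}\|_2+T^Ce^{-a/4}\|\omega_\eta\hat f\|_2.$$

Square this and sum over a maximal $r$-separated set of points $\eta\in\overline{Y(1)}$. The balls $B(\eta,r)$ cover $\operatorname{supp}\hat f$, and $\sum_\eta\omega_\eta^2\le Cr^{-d}e^{2\Phi}$. Hence
$$\|e^\Phi\hat f\|_2\le T^C\|e^\Phi\widehat{1_Uf}\|_2+T^Ce^{-a/4}\|e^\Phi\hat f\|_2.$$
All these norms are finite, because $|\Phi|\le T$ on $\mathbb R^d$. By (8) the last term can be absorbed. We conclude that $\|f\|_2\le2T^Ce^{2T}\|1_Uf\|_2$. Since $T$ is large, any $K\ge T^2$ works. ∎

## 4. Proof of Theorem 1

Take $K$ from Proposition 9, and put $\kappa=e^{-K}$, $L=e^{4K}$ and $r_j=L^{-j}$. Let $n$ be the least nonnegative integer with $L^{n+2}>1/h$. For $1\le j\le n$ we have $Kh\le r_j<1$.

Set $U_j=\{x:\operatorname{dist}(x,X)>\sigma r_j/2\}$. Proposition 9 applies to the sets $r_jY$ and $r_j^{-1}U_j$. After rescaling, it gives
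$$\operatorname{supp}\hat g\subset\overline{Y(L^j)}\quad\Longrightarrow\quad\|1_{U_j}g\|_2\ge\kappa\|g\|_2. \tag{11}$$

Fix a Schwartz function $\phi\ge0$ with $\int\phi=1$ and $\operatorname{supp}\hat\phi\subset B(0,1/2)$. Define
$$w_j=1_{X(\sigma r_j/4)}*\big(r_{j+1}^{-d}\phi(\cdot/r_{j+1})\big),\qquad\tau=\int_{|x|\ge\sigma L/4}\phi\le\frac C{\sigma L}\le\frac{\kappa^2}8.$$
Then $0\le w_j\le1$. Moreover $w_j\ge1-\tau$ on $X$, and $w_j\le\tau$ on $U_j$.

Let $f_1=f$ and $f_{j+1}=w_jf_j$. The Fourier support of $f_j$ lies within distance $\frac12(L^2+\dots+L^j)\le L^j$ of $Y$. By (11),
$$\|f_{j+1}\|_2^2\le\|f_j\|_2^2-(1-\tau^2)\|1_{U_j}f_j\|_2^2\le\big(1-\tfrac34\kappa^2\big)\|f_j\|_2^2.$$
Therefore
$$\|1_Xf\|_2\le(1-\tau)^{-n}\|f_{n+1}\|_2\le e^{n\kappa^2/4}e^{-3n\kappa^2/8}\|f\|_2=e^{-n\kappa^2/8}\|f\|_2.$$
Since $n>\log(1/h)/(4K)-2$, the last factor is at most $2h^{\kappa^2/(32K)}$. Finally $\kappa^2/(32K)\ge e^{-3K}$, which proves the theorem after increasing $C$. ∎

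## 5. Proof of Theorem 2

Write $e(t)=e^{2\pi it}$ and $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. Put
$$\omega=\nu/\sigma^d\ge1,\qquad m=\lfloor c_0\nu^{-1}\log(2\omega)\rfloor,\qquad M=2^m,\qquad\varepsilon=2\sqrt d\,\sigma.$$
The small constant $c_0=c_0(d)$ is chosen in Step 2. We then take $\nu_0$ so small that $M$ is large and $M^{-1/2}\le\varepsilon\le1/8$. This is possible because $\log(1/\sigma)\le\log\omega+\log(1/\nu)$.

### Step 1: the frequency set

Let $p$ be the largest integer with $2^{-p-4}/d\ge\nu$. Let $S$ be the set of nonnegative integers whose binary expansion has no $p$ consecutive ones. Put $\varepsilon_0=1/(8\sqrt d)$ and
$$Y^*=S^d+[-\varepsilon_0,\varepsilon_0]^d.$$

This set is $\nu$-porous on lines at all scales $r>1$. Indeed, a segment of length $r$ has a coordinate projection $I$ with $|I|\ge r/\sqrt d$, and there are two cases.

* If $r\le2^{p+2}\sqrt d$, choose a point of $I$ at distance at least $1/(2\sqrt d)$ from $\mathbb Z$. The corresponding point of the segment has distance at least $3/(8\sqrt d)\ge\nu r$ from $Y^*$.
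* Otherwise $I$ contains a dyadic interval $[k2^l,(k+1)2^l)$ with $2^l\ge|I|/4>2^p$. Its last $2^{l-p}$ integers are not in $S$. Their midpoint gives a point of the segment at distance at least $2^{l-p-1}\ge\nu r$ from $Y^*$.

Let $\mathcal A=(S\cap[0,M/2))^d$ and $a=|\mathcal A|$. Every finite sum $\sum_jM^j\alpha_j$ with $\alpha_j\in\mathcal A$ lies in $S^d$, because each block of $m$ binary digits begins with a zero.

The events "these $p$ consecutive digits are not all ones" are decreasing. They are therefore positively correlated, by Harris's inequality. Hence
$$a^2\ge(M/2)^{2d}(1-2^{-p})^{2dm}\ge cM^{2d}e^{-C\nu m}. \tag{12}$$

### Step 2: two-digit polynomials that are small on holes

For $t=1,2$ let
$$H_t=\bigcup_{0\le k<m}\{x\in\mathbb T^d:\operatorname{dist}(2^kx,\mathbb Z^d)<t\varepsilon\}.$$
The $k$-th set in $H_2$ consists of $2^{kd}$ balls of radius $\rho_k=2^{1-k}\varepsilon$. Put $s_k=\lceil2\pi e^2\sqrt d\,M^2\rho_k\rceil$, so that $s_k\ge\sqrt M$.

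Identify $\mathbb C^{\mathcal A}\otimes\mathbb C^{\mathcal A}$ with the trigonometric polynomials whose spectrum lies in $\mathcal A+M\mathcal A\subset[0,M^2)^d$. Let $W$ be the subspace of those $q$ such that, for each $k<m$, all derivatives of $q$ of order at most $s_k+d$ vanish on $2^{-k}\mathbb Z^d$. By (12),
$$\operatorname{codim}W\le C\sum_{k<m}2^{kd}(M^2\rho_k)^d\le Cm\sigma^dM^{2d}\le Cc_0\,\frac{(2\omega)^{Cc_0}\log(2\omega)}{\omega}\,a^2.$$
Choose $c_0$ so small that this is at most $a^2/4$ for every $\omega\ge1$.

Let $q\in W$ and $|\alpha|\le d+1$. On each ball of radius $\rho_k$ above, Taylor's formula gives
$$|\partial^\alpha q|\le M^C\,\frac{(2\pi\sqrt d\,M^2\rho_k)^{s_k}}{s_k!}\,\|q\|_2\le M^Ce^{-\sqrt M}\|q\|_2.$$
Choose a smooth $\chi$ supported in $H_2$, equal to $1$ on $H_1$, with $\|\chi\|_{C^{d+1}}\le M^C$. Then
$$|\widehat{\chi q}(l)|\le M^Ce^{-\sqrt M}\langle l\rangle^{-d-1}\|q\|_2\qquad(l\in\mathbb Z^d).$$

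Now take any finite family $q_b\in W$ indexed by $b\in\mathbb Z^d$. Expanding each $\chi q_b$ in its Fourier series, we get
$$\Big\|\chi\sum_bq_b\,e(M^2b\cdot x)\Big\|_2\le\sum_l\Big(\sum_b|\widehat{\chi q_b}(l)|^2\Big)^{1/2}\le M^Ce^{-\sqrt M}\Big(\sum_b\|q_b\|_2^2\Big)^{1/2}. \tag{13}$$

### Step 3: many scales at once

Let $\mathcal H=\mathbb C^{\mathcal A}$, $W_0=\mathbb C$ and $W_1=\mathcal H$. For $n\ge2$ let
$$W_n=\bigcap_{j=0}^{n-2}\mathcal H^{\otimes j}\otimes W\otimes\mathcal H^{\otimes(n-2-j)}.$$
The space $W_{n+1}$ is the intersection of $W_n\otimes\mathcal H$ and $W_{n-1}\otimes W$ inside $W_{n-1}\otimes\mathcal H\otimes\mathcal H$. Hence $D_n=\dim W_n$ satisfies
$$D_{n+1}\ge aD_n-\tfrac14a^2D_{n-1}.$$
Since $D_0=1$ and $D_1=a$, induction gives $D_{n+1}\ge\frac a2D_n>0$ for every $n$.

Take $n=\lceil e^{\sqrt M}\rceil$ and a unit vector in $W_n$. Regard it as a trigonometric polynomial $F$ with $\|F\|_2=1$ and with spectrum in $\sum_{j<n}M^j\mathcal A$. For each $0\le j\le n-2$ we can write
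$$F(x)=\sum_{\gamma\in\{0,\dots,M^j-1\}^d}e(\gamma\cdot x)\sum_bq_{\gamma,b}(M^jx)\,e(M^{j+2}b\cdot x),$$
where $q_{\gamma,b}\in W$ and $\sum_{\gamma,b}\|q_{\gamma,b}\|_2^2=1$.

After multiplication by $\chi(M^jx)$, the terms with different $\gamma$ remain orthogonal, because their spectra lie in different classes modulo $M^j$. So (13) gives
$$\int_{\{M^jx\in H_1\}}|F|^2\le M^Ce^{-2\sqrt M}.$$
Summing over $j$, we obtain
$$\int_E|F|^2\ge\tfrac12,\qquad E=\{x\in\mathbb T^d:\operatorname{dist}(2^kx,\mathbb Z^d)\ge\varepsilon\text{ for }0\le k<m(n-1)\}. \tag{14}$$

### Step 4: arbitrarily small $h$

Let $L=M^n$, let $J\ge1$, and put $h=L^{-J}$. For $t_0,\dots,t_{J-1}\in\mathbb T^d$ define
$$G(x)=\prod_{i<J}F(L^ix+t_i),\qquad X_0=\{x\in\mathbb T^d:L^ix+t_i\in E\text{ for all }i<J\}.$$
The spectrum of $G$ lies in $S^d\cap[0,h^{-1}/2)^d$. Uniqueness of base-$L$ expansions gives $\|G\|_2=1$. By (14), the average of $\int_{X_0}|G|^2$ over the $t_i$ is at least $2^{-J}$. Fix $t_i$ for which $\int_{X_0}|G|^2\ge2^{-J}$.

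Call a set of the form $\{x:\operatorname{dist}(2^kx-t,\mathbb Z^d)<\varepsilon\}$ a *family of holes of level $k$*. The set $X_0$ misses such a family at every level $0\le k<mnJ+m$, with at most $m(J+1)$ exceptions.

At each exceptional level in turn, remove one family of holes. Each family has measure at most $1/2$. By averaging over $t$, we can therefore keep at least half of the remaining $|G|^2$-mass at each removal. The resulting set $X$, regarded as a subset of $[0,1)^d$, satisfies
$$\int_X|G|^2\ge2^{-J-m(J+1)}\ge2^{-3mJ}=h^{3/n}.$$

The set $X$ is $\sigma$-porous on balls from scales $h$ to $1$. Given a ball of diameter $r\in(h,1)$, let $k$ be the least integer with $2^{-k}\sqrt d<r$. Then $1\le2^k\le2\sqrt d/r<M/h$, so $0\le k<mnJ+m$. The ball contains the centre of a hole of level $k$, and that hole has radius $2^{-k}\varepsilon\ge\sigma r$.

Finally let $\hat\phi=1_{[-\varepsilon_0,\varepsilon_0]^d}$ and $f=\phi\,G$. Then $\operatorname{supp}\hat f\subset Y^*\cap[-h^{-1},h^{-1}]^d$ and $\|f\|_2=\|\phi\|_2$. Since $|\phi|\ge c$ on $[0,1]^d$,
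$$\|1_Xf\|_2\ge c\,h^{3/(2n)}\|f\|_2.$$
Letting $J\to\infty$ gives
$$\beta_d(\sigma,\nu)\le\frac3{2n}\le\tfrac32e^{-\sqrt M}\le\exp\big(-(2\omega)^{c/\nu}\big).\qquad∎$$
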